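\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,bm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bX}{\overline{X}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\title{Quantum bilinear equations and $q$-Painlev\'e equations satisfied by refined topological string partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bershtein, Gavrylenko and Marshakov proposed that the quantum $q$-difference equations arising from cluster mutations are solved by Fourier transforms of refined topological string partition functions.
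We prove this, as an identity of formal series, for the quantum Hirota-Miwa equations of every Newton polygon with an interior lattice point and for the quantum $q$-Painlev\'e equations of all types, including $E_7^{(1)}$ and $E_8^{(1)}$.
The partition functions are defined by $K$-theoretic Donaldson-Thomas theory.
All the equations follow from one multiplication formula for generating series of framed sheaves on a Calabi-Yau threefold.
\end{abstract}

\section{Introduction}

This article concerns the solutions of the difference equations that come from mutation-periodic quivers.
Okubo \cite{Ok} obtained the quivers of the $q$-Painlev\'e I, II, III and VI equations by reducing the quiver of the Hirota-Miwa equation (see also \cite{HI}), and asked about the types $A_4^{(1)}$ and $E_n^{(1)}$ and about equations of higher order.
Quivers for all the $q$-Painlev\'e equations were then given in \cite{BGM,Mi}.
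Equations of higher order are attached to Newton polygons through dimer models \cite{GK,BGM2}.
The cluster structure also provides a quantization of these equations, with a second parameter $p$.

The central conjecture on their solutions is due to Bershtein, Gavrylenko and Marshakov \cite{BGM,BGM2}, and extends the Kyiv formula of \cite{GIL}.
It says that the tau functions are Fourier transforms of the topological string partition function of a Calabi-Yau threefold, and that the quantum equations are solved in the same way by the \emph{refined} partition function.
Classical cases were proved in \cite{JNS,BSh}, among other works.
The quantum conjecture was written out in \cite{BGM} for local $\mathbb{P}^1\times\mathbb{P}^1$.
Shchechkin \cite{Sh} derived the corresponding relations, and some with a Chern-Simons term, from the Nakajima-Yoshioka blowup equations.
Recent work on related bilinear and blowup relations includes \cite{BST,KW,Zh}.
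To our knowledge, the quantum conjecture has remained open for general polygons and for the types $E_n^{(1)}$.

In this paper we give the quantum conjecture a precise form and prove it.
We take the $K$-theoretic Donaldson-Thomas series of Nekrasov and Okounkov \cite{NO} as the definition of the refined partition function.
To a vector bundle $V$ on the surface at infinity of the threefold we attach a series $\tau(V)$ in a quantum torus.
For a line bundle it is the Fourier transform of the refined partition function (Proposition \ref{kyiv}).
Our main tool is a formula for the product $\tau(V')\tau(V'')$ (Theorem \ref{mult}).
It yields the quantum Hirota-Miwa equations for toric threefolds (Theorem \ref{HM}) and a quantization of the $E_8^{(1)}$ bilinear equations of Ohta, Ramani and Grammaticos (Theorem \ref{ORG}).
It also shows that every cluster variable of a $q$-Painlev\'e quiver is the series of an exceptional bundle on a del Pezzo surface (Theorem \ref{seed}).

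Several ingredients come from earlier work.
The multiplication formula is modelled on that of Caldero and Keller \cite{CK}, and Donaldson-Thomas theory was applied to cluster algebras in \cite{Na}.
Framed sheaves on threefolds were studied by Oprea \cite{Op}.
The method of sending an equivariant parameter to $0$ and $\infty$ is the rigidity argument of \cite{NO}, and the control of poles by fixed loci of subtori is taken from \cite{Ar}.
The dependence on framing parameters in higher rank was studied in \cite{FMR} and, in the presence of compact divisors, in \cite{DNPZ}.
The new point is that a single pole in the framing parameter produces an exchange relation.

\section{Quantum cluster algebras}

In this section, we fix our conventions for quantum seeds \cite{BZ,FG}.
Let $v$ be an indeterminate and put $p=v^2$.
We work in a skew field over $\mathbb{Q}(v)$.
Two elements quasi-commute if $ab=p^kba$ for some $k\in\Z$, and their normalized product is then $v^{-k}ab$.
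A monomial in quasi-commuting elements means a normalized Laurent monomial.
We fix a lattice of quasi-commuting monomials, which we call frozen.
For a quiver with vertices $1,\dots,N$ and without loops or 2-cycles, $\lambda_{i,j}=-\lambda_{j,i}$ denotes the signed number of arrows from $i$ to $j$.

\begin{dfn}\label{qseed}
A quantum seed consists of such a quiver and nonzero elements $x_1,\dots,x_N$, $y_1,\dots,y_N$ with the following properties.
\begin{itemize}
\item The cluster variables $x_j$ quasi-commute with each other and with the frozen monomials. No nontrivial monomial in these elements commutes with all of them.
\item The coefficient $y_k$ is the normalized product of a frozen monomial and the $x_j^{\lambda_{j,k}}$. It commutes with the frozen monomials, and $y_kx_j=p^{-\delta_{j,k}}x_jy_k$.
\end{itemize}
\end{dfn}

The $y_k$, often written $\hat y_k$, are determined by the $x_j$, and hence so is the quiver.
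They do not change when an $x_j$ is multiplied by a frozen monomial.
We identify seeds that differ in this way.

\begin{dfn}
The mutation at $k$ keeps $x_j$ for $j\neq k$ and replaces $x_k$ by
\begin{equation}\label{xmut}
x_k'=(1+v^{-1}y_k)\,m_k,
\end{equation}
where $m_k$ is the normalized product of $x_k^{-1}$ and the $x_j^{\lambda_{k,j}}$ with $\lambda_{k,j}>0$.
\end{dfn}

The result is a quantum seed for the mutated quiver \cite{BZ}.
Its coefficients are $y_k'=y_k^{-1}$ and, for $i\ne k$,
\begin{equation}\label{ymut}
\begin{aligned}
y_i'&=y_i\prod_{a=1}^{\lambda_{i,k}}\left(1+v^{2a-1}y_k\right)&&(\lambda_{i,k}\geq0),\\
y_i'&=y_i\prod_{a=1}^{\lambda_{k,i}}\left(1+v^{2a-1}y_k^{-1}\right)^{-1}&&(\lambda_{k,i}\geq0).
\end{aligned}
\end{equation}
A quantum $q$-Painlev\'e equation is the iteration of \eqref{ymut} along a mutation period of one of the $q$-Painlev\'e quivers \cite{BGM}.

\section{Tau functions and their multiplication}

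In this section, we define the series $\tau(V)$ and prove the multiplication formula.

\subsection{The threefolds}

We consider two classes of Calabi-Yau threefolds $X$ with an action of $\C^*$.
\begin{itemize}
\item[(T)] $\Delta$ is a convex lattice polygon with the origin in its interior. $X$ is the toric threefold given by a regular unimodular triangulation of $\Delta\times\{1\}$, and $\C^*$ is the subgroup $(0,0,1)$ of its torus.
\item[(P)] $X$ is the total space of the canonical bundle of a del Pezzo surface, and $\C^*$ scales the fibres.
\end{itemize}
In both cases $X$ is a projective resolution of an affine cone, the action contracts this cone to its vertex, and the holomorphic 3-form has degree one.
Let $X_c\subset X$ be the fibre over the vertex.
Let $w$ be a coordinate of degree one on $\C$, and put
\[
\bX=\left[\bigl((X\times\C)\setminus(X_c\times0)\bigr)/\C^*\right]=X\sqcup S,\qquad S=\{w=0\}.
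\]
This is a smooth Deligne-Mumford stack with projective coarse space.
In case (P), $S$ is the del Pezzo surface and $\bX$ is a $\mathbb{P}^1$-bundle over it.
In case (T), $S$ is the toric orbifold surface whose stacky fan is generated by the boundary lattice points of $\Delta$.
In both cases $R\Gamma(\cO_{\bX})=R\Gamma(\cO_S)=\C$.

The action on $X$ extends to $\bX$ by rescaling $w$, and is trivial on $S$.
We identify $p$ with the character of $\C^*$ on functions of degree one, and we choose $p^{1/2}=-v$.
Writing $K=K_S$, we have
\begin{equation}\label{canon}
K_{\bX}=\cO(-2S)\otimes p,\qquad \cO(-S)|_S=K\otimes p^{-1}.
\end{equation}
The open set $\bX\setminus X_c$ is the total space of $K^{-1}$, with projection $\pi$ to $S$.
We abbreviate $V\otimes K^j$ to $VK^j$.

Let $\Lambda$ be the numerical Grothendieck group of $\bX$.
By \eqref{canon} and Serre duality, the form
\[
\langle E,E'\rangle=\chi(E,E'(-S))
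\]
on $\Lambda$ is skew-symmetric.
We define a quantum torus by
\[
\sX^\alpha\sX^\beta=v^{\langle\alpha,\beta\rangle}\sX^{\alpha+\beta}\qquad(\alpha,\beta\in\Lambda).
\]
Fix an ample line bundle $H$ on the coarse space of $\bX$.
Let $-a(E)$ and $-b(E)$ be the coefficients of $k^1$ and $k^0$ in $\chi(E\otimes H^k)$.
We order $\Lambda$ lexicographically by $a$, then by $b$, then by any total group order.
The series $\sum c_\gamma\sX^\gamma$ with $c_\gamma\in\mathbb{Q}(v)$ and well-ordered support form the Malcev-Neumann skew field $\mathcal{K}$.
All our identities hold in $\mathcal{K}$.

The frozen monomials are the $\sX^\gamma$ with $\gamma$ supported on $S$.
For a vector bundle $U$ on $S$, regarded as a torsion sheaf on $\bX$, we write $z(U)=\sX^{[U]}$.

\subsection{Framed sheaves}

A \emph{model} of a vector bundle on $\bX\setminus X_c$ is a torsion-free sheaf on $\bX$ together with an identification with that bundle outside $X_c$.

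\begin{lem}\label{proper}
Let $\cV$ be a family of vector bundles on $\bX\setminus X_c$ over a scheme $T$ of finite type.
\begin{enumerate}
\item On the models of the bundles $\cV_t$, the function $a$ is bounded below. For fixed $a$, the function $b$ is bounded below. For fixed $a$ and $b$, the underlying sheaves form a bounded family.
\item Let $A$ be a discrete valuation ring over $T$. A model over its generic point extends uniquely to a flat family of models over $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A complete flag in the generic fibre of $\cV_t$ gives a filtration of every model $E$ with torsion-free quotients $E_i$ of rank one.
Outside $X_c$ these do not depend on $E$.
Hence $E_i=I_i\otimes L_i(D_i)$, where $L_i$ is a fixed line bundle, $D_i$ is a divisor supported on $X_c$, and $I_i$ is an ideal of codimension at least two.
Let $J_i$ be the largest ideal that agrees with $I_i$ outside $X_c$.
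It does not depend on $E$, and $G_i=(J_i/I_i)\otimes L_i(D_i)$ is a sheaf of dimension at most one supported on $X_c$.
After stratifying $T$, we may assume that $L_i$ and $J_i$ vary in flat families.
On each stratum, Riemann-Roch gives
\[
a(E)=\text{const}+\sum_i\Bigl(-\tfrac12H\cdot D_i^2+(\text{linear in }D_i)+\deg_HG_i\Bigr).
\]
The form $H\cdot D^2$ is negative definite on divisors supported on $X_c$, because they cut out exceptional curves on a general surface in a multiple of $|H|$.
Thus $a$ is bounded below, and fixing $a$ leaves finitely many possibilities for $D_i$ and $\deg_HG_i$.

The $G_i$ are then quotients of a bounded family of sheaves.
The arithmetic genus of a projective curve is bounded above in terms of its degree, so the $\chi(G_i)$ are bounded below.
Hence so is $b(E)$.
If $b$ is also fixed, the $G_i$ have finitely many Hilbert polynomials.
Then the $E_i$ form bounded families, and so do their iterated extensions.

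(2) Let $\iota$ be the inclusion of the complement of $X_c$, and let $E_\eta$ be the given model.
Define $E\subset\iota_*\cV_A$ to consist of the sections whose restriction to the generic fibre lies in $E_\eta$.
Choose a reflexive coherent extension $R$ of $\cV_A$ and a divisor $D$ supported on $X_c$ with $E_\eta\subset R(D)_\eta$.
The special fibre of $X_c$ has codimension at least two, so $E\subset R(D)$.
Thus $E$ is coherent, and it is flat over $A$.
A section of $E$ that is divisible by the uniformizer in $\iota_*\cV_A$ is divisible by it in $E$.
Hence the special fibre of $E$ has no sections supported on $X_c$, and is torsion-free.
Conversely, any flat family of models has this divisibility property, and so equals $E$.
\end{proof}

\begin{dfn}
A vector bundle $V$ on $S$ is admissible if $\Hom(V,VK^j)=0$ for all $j\geq1$.
\end{dfn}

Line bundles are admissible.
If $V'\oplus V''$ is admissible, so is every extension of $V''$ by $V'$.

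For admissible $V$, let $\mathfrak{M}(V)$ be the moduli stack of torsion-free sheaves $E$ on $\bX$, locally free along $S$, with a framing $E|_S\cong V$.
It is open in a fibre of the restriction map between the derived stacks of perfect complexes on $\bX$ and on $S$ \cite{TV}.
Its tangent complex is therefore
\begin{equation}\label{tangent}
T^{\vir}=\RHom(E,E(-S))[1].
\end{equation}
A nonzero map $E\to E(-S)$ would have a nonzero leading term along $S$ in some $\Hom(V,VK^j)$ with $j\geq1$.
So $\Hom(E,E(-S))=0$, and $\Ext^3(E,E(-S))=0$ by Serre duality.
Consequently $\mathfrak{M}(V)$ is an algebraic space, locally of finite type, and \eqref{tangent} gives a perfect obstruction theory.
This theory is equivariant for $\C^*\times\mathrm{Aut}(V)$.

Let $M(V)_\gamma$ be the $\C^*$-fixed locus of class $\gamma\in\Lambda$.
A fixed sheaf is equivariant, with weight zero on $S$.
It is locally free outside $X_c$, because the closure of every orbit there meets $S$.
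An equivariant bundle on the total space of $K^{-1}$ with weight zero on $S$ is canonically a pullback.
Hence $M(V)_\gamma$ is the space of equivariant models of $\pi^*V$ of class $\gamma$.
It is of finite type by Lemma \ref{proper}(1), and proper by Lemma \ref{proper}(2).
The fixed part of \eqref{tangent} gives it a virtual class.
We shall use the virtual localization formula of \cite{GP}, which holds for algebraic spaces of finite type without any embedding hypothesis \cite{AKLPR}.

\subsection{Tau functions}

Put $[x]=x^{1/2}-x^{-1/2}$.
On the fixed locus of a torus, let $\mathfrak{a}$ be the following multiplicative characteristic class.
For a line bundle with first Chern class $\xi$ and character $\rho$, it equals $\xi/[e^\xi]$ if $\rho=1$, and $1/[\rho e^\xi]$ otherwise.

\begin{dfn}
The tau function of an admissible bundle $V$ is
\begin{equation}\label{tau}
\tau(V)=\sum_{\gamma\in\Lambda}\tau(V)_\gamma\,\sX^\gamma,\qquad
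\tau(V)_\gamma=\int_{[M(V)_\gamma]^{\vir}}\mathfrak{a}(T^{\vir}).
\end{equation}
\end{dfn}

By Lemma \ref{proper}(1), $\tau(V)\in\mathcal{K}$.
The integral is the virtual Riemann-Roch expression \cite{FaG} for the localized Euler characteristic of the symmetrized virtual structure sheaf of \cite{NO}.

\begin{prop}\label{basic}
The series $\tau(V)$ is constant in families of admissible bundles over a smooth connected base.
Moreover,
\begin{align}
\tau(V)\,z(U)&=p^{\chi(U,V)}z(U)\,\tau(V),\label{comm}\\
\tau(VK)&=v^{-\chi(V,V)}z(V)^{-1}\tau(V).\label{twist}
\end{align}
\end{prop}

\begin{proof}
In a family, the spaces $M(V_t)_\gamma$ form a proper space over the base by Lemma \ref{proper}.
It carries a relative perfect obstruction theory, so the integral is constant \cite{BF}.
For $E$ framed by $V$ we have $\langle E,U\rangle=\chi(V,UK)=\chi(U,V)$, which gives \eqref{comm}.
The map $E\mapsto E(-S)$ identifies $M(V)_\gamma$ with $M(VK)_{\gamma-[V]}$ and preserves $T^{\vir}$.
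This gives \eqref{twist}.
\end{proof}

Let $(\beta,n)\in\Lambda$ be the class of a sheaf of dimension at most one with compact support in $X$, curve class $\beta$ and Euler characteristic $n$.
We put $Q^\beta q^n=\sX^{-(\beta,n)}$.
These elements commute with each other.
Let
\[
Z(Q,q)=\sum_{\beta,n}\mathrm{DT}_{\beta,n}(p)\,Q^\beta q^n
\]
be the $K$-theoretic Donaldson-Thomas series of $X$ \cite{NO}, taken with respect to our $\C^*$.
Its coefficients are the integrals of $\mathfrak{a}(T^{\vir})$ over the fixed loci of the Hilbert schemes of curves.

\begin{prop}\label{kyiv}
Let $L$ be a line bundle on $S$, and let $\bar L$ be a line bundle on $\bX$ extending $\pi^*L$. Then
\begin{equation}\label{eq:kyiv}
\tau(L)=\sum_D\sX^{[\bar L(D)]}\;Z\bigl(Qq^{\bar L+D},\,vq\bigr).
\end{equation}
Here $D$ runs over the lattice of compact divisors of $X$, and the first argument means that $Q^\beta$ is replaced by $Q^\beta q^{(\bar L+D)\cdot\beta}$.
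\end{prop}

This is the Fourier transform of the refined partition function.
The exponent $[\bar L(D)]$ is a cubic polynomial in $D$.
Its linear part gives the Fourier variables, and its higher terms give the classical part of the partition function.
As in \cite{BGM}, the Fourier variables do not commute with $Q$.

\begin{proof}
The equivariant models of $\pi^*L$ are the sheaves $I_C\otimes\bar L(D)$, where $C\subset X$ is an invariant compact subscheme of dimension at most one.
Since $R\Gamma(\cO_{\bX})=R\Gamma(\cO_S)=\C$, the complex $\RHom(I_C,I_C(-S))$ is the traceless part of $\RHom(I_C,I_C)$.
So for each $D$ the integrals are the $\mathrm{DT}_{\beta,n}$.
The sheaf has class $[\bar L(D)]-\sigma$, where $\sigma=(\beta,n+(\bar L+D)\cdot\beta)$ and $\langle\bar L(D),\sigma\rangle=n$.
Therefore its monomial is $v^n\sX^{[\bar L(D)]}\sX^{-\sigma}$.
\end{proof}

One may replace $Z$ by the reduced series $Z(Q,q)/Z(0,q)$ in all the bilinear equations below.
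Indeed, choose a power series $g$ with $g(q)/g(pq)=Z(0,vq)$.
Conjugation by $g(q)$ makes this replacement in \eqref{eq:kyiv}, and fixes $Q$, $q$ and the frozen monomials.
For the comparison of the reduced series with the refined topological vertex, which our proofs do not use, see \cite{NO,Ar,KLT}.

\subsection{The multiplication formula}

\begin{thm}\label{mult}
Suppose that $V'\oplus V''$ is admissible and that
\[
\Ext^1(V',V''K^j)=\Ext^1(V'',V'K^j)=0\qquad(j\geq2).
\]
Suppose that $\varepsilon_+=\dim\Ext^1(V'',V')$ and $\varepsilon_-=\dim\Ext^1(V',V'')$ are at most one.
If $\varepsilon_+=1$, assume $\Hom(V'',V')=0$ and $\chi(V'',V'')=1$.
If $\varepsilon_-=1$, assume $\Hom(V',V'')=0$ and $\chi(V',V')=1$.
Then
\begin{equation}\label{eq:mult}
\begin{aligned}
\tau(V')\tau(V'')=\tau(V'\oplus V'')
&+\varepsilon_+\,v^{-1}z(V'')\,\tau(V'\oplus V''K)\\
&+\varepsilon_-\,v\,z(V')\,\tau(V'K\oplus V'').
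\end{aligned}
\end{equation}
\end{thm}

A term with $\varepsilon_\pm=0$ is omitted.
The bundles in the remaining terms are admissible by the hypotheses.

\begin{proof}
Fix $\gamma$.
Let a second copy of $\C^*$ act on $V'$ with character $u$ and trivially on $V''$.

\emph{Step 1: a rational function of $u$.}
The fixed locus of $(\C^*)^2$ in $\mathfrak{M}(V'\oplus V'')$ consists of the direct sums $E'\oplus E''$.
In class $\gamma$ it is the finite union of the spaces $M(V')_{\gamma'}\times M(V'')_{\gamma''}$ with $\gamma'+\gamma''=\gamma$.
On such a space let $W$ be the class of $\RHom(E'',E'(-S))[1]$, equivariant for the first $\C^*$.
Its rank is $\langle\gamma',\gamma''\rangle$.
By \eqref{canon} and Serre duality,
\[
T^{\vir}=T^{\vir}_{E'}+T^{\vir}_{E''}+uW-(puW)^\vee .
\]
Let $\theta$ be the multiplicative class defined by
\[
\theta(x)=-\frac{[px]}{[x]}=v^{-1}\frac{1-px}{1-x}.
\]
The integral of $\mathfrak{a}(T^{\vir})$ over this fixed locus is
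\begin{equation}\label{f}
f(u)=\sum_{\gamma'+\gamma''=\gamma}\int\mathfrak{a}(T^{\vir}_{E'})\,\mathfrak{a}(T^{\vir}_{E''})\,\theta(uW).
\end{equation}
It is a rational function of $u$ over $\mathbb{Q}(v)$, finite at $0$ and $\infty$, whose poles lie in $p^{\Z}$.
Since $\theta(\infty)=v$, we have
\begin{equation}\label{finf}
f(\infty)=\sum v^{\langle\gamma',\gamma''\rangle}\tau(V')_{\gamma'}\tau(V'')_{\gamma''}
=\bigl(\tau(V')\tau(V'')\bigr)_\gamma.
\end{equation}

\emph{Step 2: the poles.}
Let $M_j$ be the fixed locus, in class $\gamma$, of the subtorus $u=p^{-j}$.
A sheaf in $M_j$ restricts to an equivariant bundle on $\bX\setminus X_c$, that is, to a graded locally free module over $\bigoplus_{i\geq0}K^i$.
For $j>0$ its generators are $V''$ in degree $0$ and $V'$ in degree $j$.
Such a module is determined by its part of degree $j$, which is an arbitrary extension of $V'$ by $V''K^j$.
This extension has no automorphisms, by admissibility.
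For $j<0$ the roles of $V'$ and $V''$ are exchanged.
Thus these framed bundles have the fine moduli space
\[
\mathbb{A}_j=\begin{cases}\Ext^1(V',V''K^j)&(j>0),\\ 0&(j=0),\\ \Ext^1(V'',V'K^{-j})&(j<0).\end{cases}
\]
The space $M_j$ parametrizes the equivariant models of the universal family.
By Lemma \ref{proper} it is proper over $\mathbb{A}_j$.
By the hypotheses and Serre duality on $S$, we have $\dim\mathbb{A}_{\pm1}=\varepsilon_\pm$, and all the other $\mathbb{A}_j$ are zero.

Put $u=p^{-j}e^s$, and regard $s$ as the equivariant parameter of the second $\C^*$ acting on $M_j$.
The class $\mathfrak{a}(T^{\vir})$ formed with respect to the subtorus lies in the completed equivariant cohomology of $M_j$ over $\mathbb{Q}(v)$.
If $\mathbb{A}_j=0$, then $M_j$ is proper, so the integral of this class over $[M_j]^{\vir}$ is a power series in $s$.
By virtual localization this integral is the expansion of $f(p^{-j}e^s)$.
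Hence $f$ is regular at $p^{-j}$.
For $j=0$, setting $s=0$ gives
\begin{equation}\label{fone}
f(1)=\tau(V'\oplus V'')_\gamma.
\end{equation}
This identity uses only the admissibility of $V'\oplus V''$.

If $\mathbb{A}_j$ is a line, the second $\C^*$ acts on it with weight $\pm s$.
We then integrate over the Gysin restriction of $[M_j]^{\vir}$ to the fibre over $0$, which is proper and contains all the fixed points.
Localization shows that $sf(p^{-j}e^s)$ is a power series, so the pole is at most simple.
Therefore
\begin{equation}\label{pf}
f(u)=f(\infty)+\frac{R_+}{1-pu}+\frac{R_-}{1-p^{-1}u},
\end{equation}
where $R_\pm=0$ if $\varepsilon_\pm=0$.

\emph{Step 3: the residues.}
Let $\varepsilon_+=1$.
We have $\Ext^2(V'',V')=\Hom(V',V''K)^*=0$, so $\chi(V'',V')=-1$.
Let $\tilde f$ be the function \eqref{f} for the pair $(V',V''K)$ and the class $\gamma-[V'']$.
Its fixed loci are obtained from those of $f$ by replacing $E''$ with $E''(-S)\otimes p$, which has weight zero on $S$.
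The sequence $0\to E'(-S)\to E'\to V'\to0$ shows that $W$ is replaced by
\[
p^{-1}\bigl(W-\chi(V'',V')\bigr)=p^{-1}(W+1).
\]
Hence $\tilde f(pu)=\theta(u)f(u)$.
We let $u\to p^{-1}$ and apply \eqref{fone} to $\tilde f$.
This gives
\[
R_+=(v-v^{-1})\,\tau(V'\oplus V''K)_{\gamma-[V'']}.
\]
Exchanging $V'$ and $V''$ replaces $u$ by $u^{-1}$.
So for $\varepsilon_-=1$ we get
\[
R_-=-(v-v^{-1})\,\tau(V'K\oplus V'')_{\gamma-[V']}.
\]

Now put $u=1$ in \eqref{pf} and use \eqref{finf} and \eqref{fone}.
The result is
\[
\bigl(\tau(V')\tau(V'')\bigr)_\gamma=\tau(V'\oplus V'')_\gamma
+\varepsilon_+v^{-1}\tau(V'\oplus V''K)_{\gamma-[V'']}
+\varepsilon_-v\,\tau(V'K\oplus V'')_{\gamma-[V']}.
\]
For $\varepsilon_+=1$ we have $\chi(V'',V'\oplus V''K)=-1+1=0$.
Thus multiplication by $z(V'')$ shifts the exponents of $\tau(V'\oplus V''K)$ without introducing a power of $v$.
The same holds for the last term, and \eqref{eq:mult} follows.
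\end{proof}

\section{Bilinear equations satisfied by tau functions}

In this section, we derive equations that involve only the series \eqref{eq:kyiv}.
Line bundles are written additively.

\subsection{The quantum Hirota-Miwa equation}

Let $X$ be of class (T).
Let $b_1,\dots,b_r$ be the boundary lattice points of $\Delta$ in cyclic order, and let $D_1,\dots,D_r$ be the corresponding divisors of $S$.
Then $K=-\sum D_i$.
Choose four of the segments $[b_i,b_{i+1}]$, lying on four different sides of $\Delta$.
They cut the set of boundary points into four consecutive arcs.
Let $A_1,\dots,A_4$ be the sums of the $D_i$ over these arcs.

\begin{thm}\label{HM}
For every $L\in\Pic(S)$, the series \eqref{eq:kyiv} satisfy
\begin{equation}\label{eq:HM}
\begin{aligned}
\tau(L)\,\tau(L+A_1+A_3)={}&\tau(L+A_1)\,\tau(L+A_3)\\
&+v^{-1}z(L+A_1+A_3)\,\tau(L-A_2)\,\tau(L-A_4).
\end{aligned}
\end{equation}
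The two tau functions in each product on the right commute.
Reversing the product on the left replaces $v^{-1}$ by $v$.
\end{thm}

By \eqref{twist}, up to frozen factors $\tau(L)$ depends only on the class of $L$ in $\Pic(S)/\Z K$.
The map $\sum n_iD_i\mapsto(n_{i+1}-n_i)_i$ identifies this group with a quotient of the root lattice of type $A_{r-1}$ by a sublattice of rank two.
So \eqref{eq:HM} is a quantum, nonautonomous, doubly periodic reduction of the Hirota-Miwa equation.
When the faces of a minimal dimer model with polygon $\Delta$ are labelled by the discrete Abel map \cite{Fo}, the exchange relations of spider moves have this form.

\begin{proof}
We recall the cohomology of line bundles on a toric stack \cite{BH}.
The group $H^1(\sum n_iD_i+jK)$ is a direct sum over the integral affine functions $\varphi$ on $\Z^2$ with $\varphi(0)=-j$.
Put $g_i=n_i+\varphi(b_i)$.
If $\{i\mid g_i<0\}$ consists of $c\geq2$ cyclic arcs, the summand has dimension $c-1$.
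Otherwise it is zero.

We apply this to the divisors $-A_1-A_3$, $A_1-A_3$ and $A_2-A_4$.
In each case $n_i$ jumps by $\pm1$ across the four chosen segments and is constant elsewhere.

Let $\varphi$ be nonconstant.
The boundary of $\Delta$ consists of a path on which $\varphi$ increases, a top face, a path on which $\varphi$ decreases, and a bottom face.
On the two paths $\varphi$ changes by at least one at each step.
So $g$ is weakly increasing on the first and weakly decreasing on the second.
Each of the two faces contains at most one chosen segment, so $g$ is monotone on it.
Hence $g$ is cyclically unimodal, and $\varphi$ contributes nothing.

For constant $\varphi$, the set $\{g_i<0\}$ is disconnected only for the divisor $-A_1-A_3$ and $\varphi=0$, when it has two arcs.
Thus for all $j\in\Z$,
\begin{equation}\label{h1}
h^1(-A_1-A_3+jK)=\delta_{j,0},\qquad h^1(A_1-A_3+jK)=h^1(A_2-A_4+jK)=0.
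\end{equation}

Each $\Hom$ group that must vanish below is the space of sections of the negative of a nonzero effective divisor.
By \eqref{h1} and Serre duality, Theorem \ref{mult} applies to $V'=L$, $V''=L+A_1+A_3$ with $(\varepsilon_+,\varepsilon_-)=(1,0)$.
Since $A_1\cap A_3=A_2\cap A_4=\emptyset$, we have the Koszul sequences
\begin{gather*}
0\to V'\to(L+A_1)\oplus(L+A_3)\to V''\to0,\\
0\to V''K\to(L-A_2)\oplus(L-A_4)\to V'\to0.
\end{gather*}
Scaling an extension class to zero gives a family of admissible bundles.
So by Proposition \ref{basic} we may replace $V'\oplus V''$ and $V'\oplus V''K$ in \eqref{eq:mult} by the two middle terms.
By \eqref{h1}, Theorem \ref{mult} applies with $\varepsilon_\pm=0$ to the two summands of each middle term, in either order.
This proves \eqref{eq:HM} and the commutativity.
Exchanging $V'$ and $V''$ gives the last assertion.
\end{proof}

\subsection{The discrete Toda equation and the $q$-Painlev\'e I equation}

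We write out two reductions with $r=4$.
In both, we choose one line bundle in each class modulo $K$.
The symbols $\alpha$ and $\beta$ denote frozen monomials multiplied by powers of $v$, which are determined by \eqref{comm}, \eqref{twist} and \eqref{eq:HM}.

Let $\Delta$ be a translate of the polygon with vertices $(0,0)$, $(0,-1)$, $(N,0)$, $(N-k,1)$, where $N\geq2$ and $0\leq k<N$.
The group $\Pic(S)/\Z K$ is generated by $D_1+D_2$ and $D_2=D_4$, with the relation $N(D_1+D_2)+kD_2=0$.
Let $\tau_{n,m}$ correspond to $n(D_1+D_2)+mD_2$.
Taking $A_1=D_2$ and $A_3=D_4$, we obtain
\begin{equation}
\tau_{n,m-1}\tau_{n,m+1}=\alpha_{n,m}\tau_{n,m}^2+\beta_{n,m}\tau_{n+1,m}\tau_{n-1,m},\qquad\tau_{n+N,m+k}=\tau_{n,m}.
\end{equation}
This is the quantum form of the nonautonomous Toda equation that \cite{BGM2} associates with $SU(N)$ gauge theory at Chern-Simons level $k$.

Next let $\Delta$ have vertices $(1,0)$, $(0,1)$, $(-1,1)$, $(0,-1)$.
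Then $\Pic(S)/\Z K\cong\Z$, and $D_1,\dots,D_4$ have images $2,-3,2,-1$.
We obtain
\begin{equation}
\tau_n\tau_{n+4}=\alpha_n\tau_{n+2}^2+\beta_n\tau_{n+3}\tau_{n+1}.
\end{equation}
This is the quantum nonautonomous form of the bilinear $q$-Painlev\'e I equation of \cite{Ok}.

\subsection{The bilinear equations of type $E_n^{(1)}$}

Let $X$ be of class (P), where $S$ has degree $d\leq5$.
We identify curves on $S$ with curves in the zero section of $X$.
Choose a conic bundle on $S$ with fibre class $F$.
It has $8-d$ singular fibres $\ell_i+\ell_i'$.
For $L\in\Pic(S)$ put
\[
\mu_i=v^{-1}Q^{\ell_i}q^{L\cdot\ell_i}+v\,Q^{\ell_i'}q^{L\cdot\ell_i'}.
\]

\begin{thm}\label{ORG}
For any three singular fibres and every $L$, the series \eqref{eq:kyiv} satisfy
\begin{equation}\label{eq:ORG}
\begin{aligned}
(\mu_2-\mu_3)\,\tau(L+\ell_1)\tau(L+\ell_1')
&+(\mu_3-\mu_1)\,\tau(L+\ell_2)\tau(L+\ell_2')\\
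&+(\mu_1-\mu_2)\,\tau(L+\ell_3)\tau(L+\ell_3')=0.
\end{aligned}
\end{equation}
\end{thm}

For $d=1$ the group $\Pic(S)/\Z K$ is the $E_8$ lattice, and the vectors $(\ell_i-\ell_i')/2$ are orthonormal for the negative of the intersection form.
At $p=1$ each difference $\mu_j-\mu_k$ is a common factor times a product of two hyperbolic sines.
Then \eqref{eq:ORG} is the bilinear form of the $q$-Painlev\'e equation of type $E_8^{(1)}$ \cite{ORG}.
The degrees $d=2,3,4,5$ correspond to $E_7^{(1)}$, $E_6^{(1)}$, $D_5^{(1)}$ and $A_4^{(1)}$.

\begin{proof}
Let $\ell+\ell'$ be a singular fibre, with its components in either order.

\emph{Step 1: cohomology.}
For $j\geq0$ the class $\ell-\ell'+jK$ is nonzero and has nonpositive anticanonical degree, so it has no sections.
Since $\chi(\ell-\ell')=-1$, we get $h^1(\ell-\ell')=1$.

We claim that $H^1(\ell-\ell'-iK)=0$ for $i\geq1$.
This bundle has degree $i-2\geq-1$ on $\ell$.
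So it is enough to show that $H^1(K+P)=0$, where $P=-(i+1)K-\ell'$.
Two $(-1)$-curves have intersection number at most $1+2/d$, by the Hodge index theorem.
Hence $P$ is nef and big unless $d=i=1$, and Kawamata-Viehweg vanishing applies.
If $d=i=1$, then $P$ is a $(-1)$-curve, and $H^1(K+P)=H^1(-P)^*=0$.

By Serre duality, Theorem \ref{mult} now applies to $V'=L+\ell$, $V''=L+\ell'$ with $\varepsilon_+=\varepsilon_-=1$.

\emph{Step 2: the first term of \eqref{eq:mult}.}
We have $H^0(F+K)=H^1(F+K)=0$.
So for every $x\in S$ the group $\Ext^1(I_x(F),\cO)$ is one-dimensional, and the Serre construction gives a vector bundle
\[
0\to\cO\to B_x\to I_x(F)\to0.
\]
These bundles form families locally on $S$.
They are admissible, because $nF+jK$ has negative degree on $F$ for $j\geq1$.
For $x=\ell\cap\ell'$ the Koszul complex gives $B_x=\cO(\ell)\oplus\cO(\ell')$.
Hence $\Phi=\tau(V'\oplus V'')$ does not depend on the singular fibre.

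\emph{Step 3: the other two terms.}
Put $G=\cO\oplus\cO(\ell'+K)$.
Then $G(\ell)|_\ell\cong\cO_\ell(-1)\otimes\C^2$.
For each line in $\C^2$, the inverse image in $G(\ell)$ of the corresponding subbundle is a vector bundle containing $G$.
This family over $\mathbb{P}^1$ contains both $\cO(\ell)\oplus\cO(\ell'+K)$ and $\cO\oplus\cO(F+K)$.
Its members are admissible, since $\Hom(G,G(\ell+jK))=0$ for $j\geq1$.
Indeed, none of $\ell+jK$, $F+(j+1)K$ and $\ell-\ell'+(j-1)K$ is effective.
Therefore
\[
\tau(V'\oplus V''K)=\tau(V'K\oplus V'')=\Psi,\qquad\Psi=\tau\bigl(L\oplus(L+F+K)\bigr),
\]
and \eqref{eq:mult} becomes
\begin{equation}\label{pencil}
\tau(L+\ell)\tau(L+\ell')=\Phi+\bigl(v^{-1}z(L+\ell')+v\,z(L+\ell)\bigr)\Psi.
\end{equation}

\emph{Step 4: the coefficients.}
Let $m+m'$ be any singular fibre, with its components in either order.
The class $[L+\ell']-[L+m']$ on $S$ has rank zero, first Chern class $m-\ell$ and Euler characteristic $L\cdot(m-\ell)$.
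Since $K\cdot(m-\ell)=0$, it has the same image in $\Lambda$ whether it is placed at infinity or on the zero section.
Classes supported on these two disjoint surfaces pair to zero.
Hence $z(L+\ell')=\zeta\,Q^\ell q^{L\cdot\ell}$ with $\zeta$ independent of $\ell$.
So \eqref{pencil} reads
\[
\tau(L+\ell_i)\tau(L+\ell_i')=\Phi+\zeta\mu_i\Psi .
\]
The same pairing argument shows that the elements $z(L+\ell)$ commute with each other, and hence so do the $\zeta\mu_i$.
We multiply the last identity on the left by $\zeta\mu_j-\zeta\mu_k$ and sum over the cyclic permutations $(i,j,k)$ of $(1,2,3)$.
The terms with $\Phi$ and $\Psi$ cancel, and removing the left factor $\zeta$ gives \eqref{eq:ORG}.
\end{proof}

\section{Quantum $q$-Painlev\'e equations satisfied by ratios of tau functions}

In this section, $X$ is of class (P), $S$ has any degree $d$, and $N=12-d$.
We show that the tau functions solve the dynamics \eqref{ymut} along every sequence of mutations.

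\subsection{Helices and their quivers}

\begin{dfn}
A geometric helix is a sequence $(V_i)_{i\in\Z}$ of vector bundles on $S$ such that $V_{i-N}=V_iK$, any $N$ consecutive members form a full exceptional collection, and $\Ext^n(V_i,V_j)=0$ for $n>0$ and $i\leq j$.
A set of $N$ consecutive members is called a thread.
\end{dfn}

The definition and Serre duality give
\begin{equation}\label{helix}
\Ext^1(V_i,V_j)=0\quad(i,j\in\Z),\qquad\Hom(V_i,V_j)=0\quad(i>j).
\end{equation}
We use the main theorem of Bridgeland and Stern in the following form, which is how the mutated helix is constructed in their proof.

\begin{thm}[\cite{BS}]\label{BSthm}
Every del Pezzo surface has a geometric helix.
The quiver of a geometric helix, with vertex set $\Z/N\Z$, has no loops or 2-cycles.
The minimal resolution of the simple module at $k$ gives an exact sequence
\begin{equation}\label{four}
0\to V_kK\to B_k'\to B_k\to V_k\to0.
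\end{equation}
Here $B_k$ has one summand of the form $V_jK^n$ for each arrow $k\to j$, and $B_k'$ has one for each arrow $j\to k$.
The map $\Hom(V_i,B_k)\to\Hom(V_i,V_k)$ has a cokernel of dimension $\delta_{i,k}$, for $i\in\Z$.
Put $V_k^*=\ker(B_k\to V_k)$.
Replacing the bundles $V_kK^n$ by the bundles $V_k^*K^n$, and reordering, gives a geometric helix.
\end{thm}

The ten deformation types of del Pezzo surfaces give the ten mutation classes of $q$-Painlev\'e quivers \cite{BGM,Mi}; see also \cite{Bo}.
The quivers of \cite{Ok} for the $q$-Painlev\'e I, II, III and VI equations belong to the blowups of $\mathbb{P}^2$ at $1$, $2$, $3$ and $5$ points.

\subsection{The solution}

\begin{thm}\label{seed}
For every geometric helix, its quiver and the elements
\begin{equation}\label{solution}
x_k=\tau(V_k),\qquad y_k=z(V_k)\,\tau(B_k')\,\tau(B_k)^{-1}\qquad(k=1,\dots,N)
\end{equation}
form a quantum seed in $\mathcal{K}$.
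The mutation of this seed at $k$ is the seed of the mutated helix.
In particular, \eqref{solution} solves every quantum $q$-Painlev\'e equation of the type attached to $S$.
\end{thm}

The solution is general, in the sense that the monomials in the cluster and frozen variables are linearly independent.
This follows from the first condition of Definition \ref{qseed}.
Whenever $V_k$ is a line bundle, $x_k$ is the series \eqref{eq:kyiv}.
For $d\geq3$ there are geometric helices of line bundles \cite{HP}, so one can start from a seed consisting of such series.
For $d\leq2$ the seeds also contain tau functions of higher rank, while Theorem \ref{ORG} gives equations for those of rank one alone.

\begin{proof}
\emph{Step 1: the $x_k$ are nonzero.}
Put $V=V_k$, and extend $\pi$ to the projection $\bX\to S$.
We compute the coefficient of $\sX^{[\pi^*V]}$ in $\tau(V)$.
On $X$, an equivariant model of $\pi^*V$ is a graded module $\bigoplus_iE_iK^{-i}$.
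The subsheaves $E_i\subset V$ increase with $i$, vanish for $i\ll0$, and equal $V$ for $i\gg0$.
If the model has class $[\pi^*V]$, then numerically on $S$
\[
\sum_{i<0}[E_iK^{-i}]=\sum_{i\geq0}[(V/E_i)K^{-i}].
\]
An exceptional bundle on a del Pezzo surface is slope semistable with respect to $-K$ \cite{KO}.
So the function $\deg-\operatorname{slope}(V)\cdot\operatorname{rank}$ is negative on each nonzero term on the left, and nonnegative on each term on the right.
Hence the left side has no nonzero terms, and then neither has the right side.
The only model of this class is thus $\pi^*V$.
Its tangent complex \eqref{tangent} vanishes, because $R\pi_*\cO(-S)=0$.
So the coefficient is $1$.

\emph{Step 2: the commutation relations.}
By \eqref{helix}, a direct sum of members of one thread is admissible, and Theorem \ref{mult} applies to any two such sums with $\varepsilon_\pm=0$.
Thus the $x_j$ commute, and the tau function of such a sum is the product of those of its summands.
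The classes of a thread form a basis of the Grothendieck group of $S$, on which $\chi$ is nondegenerate.
By \eqref{comm}, a monomial commuting with all the $x_j$ therefore has trivial frozen part.
If it also commutes with the frozen monomials, it is trivial.

By \eqref{twist}, a change of thread multiplies the $x_j$ by frozen monomials.
To treat the vertex $k$, we may therefore use the thread that ends with $V=V_k$.
We omit the index $k$ from $B_k$, $B_k'$ and $V_k^*$.

The bundles $V$, $VK$ and $V^*$ are indecomposable, and none of them is a summand of $B$ or $B'$.
Hence in the two sequences
\begin{equation}\label{two}
0\to V^*\to B\to V\to0,\qquad0\to VK\to B'\to V^*\to0
\end{equation}
every summand of the middle term receives a nonzero map from the left term and has a nonzero map to the right term.
So every summand of $B'$ maps nontrivially to a summand of $B$, and every summand of $B$ receives a nonzero map from a summand of $B'$.
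By \eqref{helix}, all these summands lie strictly between $VK$ and $V$, and thus belong to our thread.

For a member $U$ of the thread, $\chi(V,U)$ is $1$ if $U=V$ and $0$ otherwise.
Hence $y_k$ is the normalized product of $z(V)$ and the $x_j^{\lambda_{j,k}}$, and $y_kx_j=p^{-\delta_{j,k}}x_jy_k$.
Every exponent occurring in $y_k$ restricts on $S$ to the class $[V]-[VK]+[B']-[B]$, which is zero by \eqref{four}.
So $y_k$ commutes with the frozen monomials, and we have a quantum seed.

\emph{Step 3: the exchange relation.}
The bundle $V^*$ is a subsheaf of $B$ and a quotient of $B'$.
By \eqref{helix} it follows that $V^*\oplus V$ is admissible and that $\Hom(V,V^*)=0$.
The first sequence in \eqref{two}, together with \eqref{helix}, gives
\[
\Ext^1(V,V^*K^j)=\operatorname{coker}\bigl(\Hom(VK^{-j},B)\to\Hom(VK^{-j},V)\bigr).
\]
This has dimension $\delta_{j,0}$ by Theorem \ref{BSthm}.
By Serre duality, Theorem \ref{mult} applies to $(V',V'')=(V^*,V)$ with $(\varepsilon_+,\varepsilon_-)=(1,0)$.
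We degenerate the extensions \eqref{two} to direct sums and use Proposition \ref{basic}.
The result is
\[
\tau(V^*)\,\tau(V)=\tau(B)+v^{-1}z(V)\,\tau(B')=(1+v^{-1}y_k)\,\tau(B).
\]
Thus $\tau(V^*)$ is the cluster variable $x_k'$ of \eqref{xmut}.
A seed is determined by its cluster variables, so the mutated seed is the seed of the mutated helix.
The last assertion follows by induction on the number of mutations.
\end{proof}

\section{Conclusion}

We have proved that Fourier transforms of refined partition functions satisfy the quantum Hirota-Miwa equations of every Newton polygon with an interior lattice point, for every regular unimodular triangulation.
We have also proved the quantum bilinear equations of type $E_n^{(1)}$, and solved the quantum $q$-Painlev\'e equations of all types by series attached to exceptional bundles.
In each case the equation is the partial fraction expansion \eqref{pf}.

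Our solutions are formal series, and we have not studied their convergence.
The elliptic Painlev\'e equation lies outside our setting, since the corresponding threefold is not a resolution of an affine cone.
It would also be interesting to find the analogue of \eqref{eq:mult} when the extension groups have higher dimension, in which case poles of higher order can occur.

\end{document}
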